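# Martio's conjecture in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in all sufficiently large dimensions, the inner dilatation of a branched quasiregular map is at least the minimum of its local index on the branch set. In particular, a nonconstant quasiregular map with inner dilatation less than 2 is a local homeomorphism. Both statements are sharp. This confirms, in all but finitely many dimensions, a conjecture posed by Martio, Rickman and Väisälä in 1971.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a domain. A continuous map $f\in W^{1,n}_{\rm loc}(\Omega;\mathbb R^n)$ is *quasiregular* if $\|Df\|^n\le KJ_f$ a.e. for some $K$. Its *inner dilatation* $K_I(f)$ is the least $K$ such that $J_f\le K\min_{|\xi|=1}|Df\,\xi|^n$ a.e. The *branch set* $B_f$ is the set where $f$ is not a local homeomorphism. For nonconstant $f$, the local index $i(x,f)$ is at least 2 on $B_f$.

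The winding map $w_k(r,\theta,z)=(r,k\theta,z)$ has inner dilatation $k$, and it has index $k$ on its branch set. *Martio's conjecture* [MRV] states that for $n\ge3$ a nonconstant quasiregular map with $K_I(f)<2$ has no branch points. Kovalev and Onninen recall this problem in [KO], where they obtain invertibility from a spectral condition on $Df$ instead (see also [KOR]). The *strong* form of the conjecture, formulated by Tengvall [T1], is $K_I(f)\ge\min_{B_f}i(\cdot,f)$.

The best previous results, to my knowledge, are the following.

* Gol'dshtein [G] and Martio, Rickman and Väisälä [MRV] proved that $B_f=\emptyset$ if $K_I(f)<1+\varepsilon(n)$. Rajala [Ra] gave an explicit $\varepsilon(n)$, which is very small and depends on $n$.
* Martio [M] proved that $K_I(f)\ge(1-2/n)^{n-1}\min_{B_f}i(\cdot,f)$. The factor here is less than $e^{-2}$. He also proved the conjecture when $B_f$ contains a rectifiable arc. See [Ri, §III.5].
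* The strong conjecture holds for maps of bounded length distortion (Kauranen, Luisto and Tengvall [KLT]), and under an integrability assumption on $1/J_f$ (Tengvall [T1]).

Without extra assumptions the conjecture was not known in any dimension.

**Theorem 1.** *There is an absolute constant $n_0$ such that, for $n\ge n_0$, every nonconstant quasiregular map $f:\Omega\to\mathbb R^n$ with $B_f\neq\emptyset$ satisfies*
$$K_I(f)\ \ge\ \min_{x\in B_f}i(x,f).$$

**Corollary 2.** *Let $f:\Omega\to\mathbb R^n$ be nonconstant and quasiregular.*

1. *If $n\ge n_0$ and $K_I(f)<2$, then $f$ is a local homeomorphism. If also $\Omega=\mathbb R^n$, then $f$ is a homeomorphism.*
2. *If $n\ge n_0$ and $f=h_1\circ w_k\circ h_2$ with $h_1,h_2$ homeomorphisms of $\mathbb R^n$, then $K_I(f)\ge k$.*
3. *There is $K_0>1$, independent of $n\ge3$, such that $K_I(f)<K_0$ implies $B_f=\emptyset$.*

The global statement in (1) uses Zorich's theorem [Z]. Part (2) answers a question in [T2] for $n\ge n_0$. Part (3) combines (1) with [MRV].

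The conjecture remains open for $3\le n<n_0$. The constant $n_0$ comes from elementary inequalities and is computable, but it is large and I have not computed it.

**Method.** A counterexample blows up to a branched cover of $S^n$ that is totally ramified over its set $F$ of branch values. Near the hyperbolic convex hull of $F$ we construct a bounded function whose Hessian has uniformly positive trace on every subspace of codimension two. Morse theory then shows that $S^n\setminus F$ is simply connected, which is absurd.

Several ingredients are classical. Balancing a map before applying the Poincaré inequality is Hersch's idea [H]. The barycenter map is that of Douady–Earle [DE] and Besson–Courtois–Gallot [BCG]; Pankka and Souto [PS] used it for quasiregular maps. The Morse theory of partially convex functions goes back to Sha [S] and Wu [W], and we combine it with the Omori–Yau penalization.

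**Conventions.** We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, $\|\cdot\|$ for the operator norm, and $N=n+1$. We assume $n\ge40$. We use these standard facts from [Ri].

* Nonconstant quasiregular maps are discrete, open and sense-preserving.
* The sets $B_f$ and $f(B_f)$ have measure zero and topological dimension at most $n-2$.
* Locally bounded families with bounded dilatation are normal, and $K_I$ is lower semicontinuous under locally uniform convergence.
* An isolated singularity is removable, for maps into $S^n$, if an open set is omitted near it.

## 2. Reduction to the sphere

**Lemma 3.** *Let $f_j:B(0,R_j)\to\mathbb R^n$, $R_j\to\infty$, be quasiregular and at most $k$-to-one. Suppose that $K_I(f_j)\le K$, $f_j^{-1}(0)=\{0\}$, $i(0,f_j)=k$ and $\max_{|x|\le1}|f_j|=1$. Then a subsequence converges locally uniformly to a map $f$ that extends to a quasiregular self-map of $S^n=\mathbb R^n\cup\{\infty\}$ of degree $k$, with $K_I(f)\le K$.*

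*Proof* (compare [MSV]). Fix $R>1$ and put $t=\log\max_{|x|\le R}|f_j|$. The function $\min(1,t^{-1}\log^+|f_j|)$ vanishes on the unit ball. By openness it equals 1 somewhere on each sphere $|x|=r\in[R,2R]$. The Sobolev embedding on spheres and the Poincaré inequality bound its $n$-energy below by a positive constant depending on $n,R$. A change of variables bounds this energy above by $C(n,K)k\,t^{1-n}$. So the $f_j$ are locally bounded.

A limit $f$ is nonconstant and has $K_I(f)\le K$. By stability of the degree, it is at most $k$-to-one and $i(0,f)=k$. Hence $f$ omits a neighborhood of $0$ near $\infty$, and it extends to a map of degree $k$. ∎

Suppose that Theorem 1 fails for $f_0$, so that $K:=K_I(f_0)<k:=\min_{B_{f_0}}i(\cdot,f_0)$. Apply Lemma 3 to rescalings $f_j$ of $f_0$ at a point of index $k$. A discrete open limit of local homeomorphisms is a local homeomorphism [KO, Proposition 7]. So every finite branch point of the limit is a limit point of branch points of the $f_j$, and it has index at least $k$. We obtain a map with the following properties, which is fixed from now on:

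> $f:S^n\to S^n$ is quasiregular of degree $k\ge2$, $K_I(f)\le K<k$, and every point of $F=f(B_f)$ has exactly one preimage.

The covering $S^n\setminus B_f\to S^n\setminus F$ is connected and nontrivial. Hence $S^n\setminus F$ is not simply connected, and in particular $F$ has at least two points. We will reach a contradiction when $n$ is large.

## 3. A topological lemma

Let $\mathbb H$ be hyperbolic $N$-space, with origin $o$ and boundary $S^n\subset\mathbb R^N=T_o\mathbb H$. The letter $T$ always denotes an $(n-1)$-dimensional subspace of a tangent space of $\mathbb H$. We write $\Delta_T$ for the trace of the Hessian on $T$, and $\nabla_T$ for the projection of the gradient to $T$.

Let $\mathcal C\subset\mathbb H$ be the closed convex hull of $F$. Put $d=\operatorname{dist}(\cdot,\mathcal C)$ and $W=\{d\le2\}$.

**Lemma 4.** *Let $(\Phi_\alpha)$ be a family of smooth functions on $\mathbb H$ whose supremum $\Phi$ is bounded and continuous on $W$. Suppose there are $\kappa_1,\kappa_2>0$ such that*
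$$\Delta_T\Phi_\alpha(b)\ge\kappa_1\ \text{ for all }T,\qquad|\nabla\Phi_\alpha(b)|\le\kappa_2,$$
*whenever $b\in W$ and $\Phi_\alpha(b)\ge\Phi(b)-1$. Then $S^n\setminus F$ is simply connected.*

*Proof.* We may assume $o\in\mathcal C$. Radial projection from $o$ then maps $\mathbb H\setminus\mathcal C$ into $S^n\setminus F$. Given a smooth loop in $S^n\setminus F$, push it radially inward to a loop in $\{d>2\}$. Span the new loop by a smooth map of a disc into $\mathbb H$. It suffices to move this disc off $\mathcal C$ while keeping its boundary off $\mathcal C$.

Let $\varrho=\log\cosh\operatorname{dist}(\cdot,o)$, so that $|\nabla\varrho|\le1$ and $\nabla^2\varrho\le I$. The disc lies in some set $\{\varrho<R_0\}$. Let $W_R=W\cap\{\varrho\le R\}$, with $R$ large.

Choose finitely many $\Phi_\alpha$ whose maximum exceeds $\Phi-\frac12$ on $W_R$, and put $\Psi=t^{-1}\log\sum e^{t\Phi_\alpha}$. The gradient of $\Psi$ is a convex combination of the $\nabla\Phi_\alpha$. Its Hessian dominates the same combination of the Hessians. Terms with $\Phi_\alpha<\Phi-1$ have weight at most $e^{-t/2}$. So for large $t$, on $W_R$,
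$$|\Psi-\Phi|\le1,\qquad|\nabla\Psi|\le\kappa_2+1,\qquad\Delta_T\Psi\ge\kappa_1/2.$$

Consider $\Psi+(\kappa_2+2)d^2-\varepsilon\varrho$, where $\varepsilon=\min(1,\kappa_1/(4n))$. The function $d^2$ is convex and $C^1$. Convolution over the isometry group approximates it in $C^1(W_R)$ by smooth convex functions. After this approximation and a small perturbation, we obtain a Morse function $\Gamma$ near $W_R$ with these properties:

1. $\Delta_T\Gamma>0$ on $W_R$ for all $T$.
2. $\langle\nabla\Gamma,\nabla d\rangle>0$ on $W_R\cap\{d\ge1\}$.
3. Every value of $\Gamma$ on $W_R\cap\{\varrho\ge R-1\}$ is below every value on $W\cap\{\varrho\le R_0\}$.

Property 3 holds for large $R$ because the bound on $\Psi$ does not depend on $R$.

Flow along $\chi\nabla\Gamma$, where $\chi\ge0$ is smooth, is supported in the interior of $W_R$, and equals 1 on $\{d\le\frac32,\ \varrho\le R-1\}$. The set $\{d>1\}$ is forward invariant by property 2. By property 3, a trajectory that starts in $\{\varrho<R_0\}$ and never enters $\{d>1\}$ stays in $\{d\le1,\ \varrho<R-1\}$. It therefore converges to a critical point of $\Gamma$.

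By property 1, the Hessian at each critical point has at least three positive eigenvalues. So the finitely many stable manifolds have codimension at least three, and a generic small perturbation of the disc misses them. By compactness, the flow carries the perturbed disc into $\{d>1\}$ in finite time. It does not move the boundary. ∎

## 4. Poincaré quotients

For $b=\exp_o\alpha$, let $\gamma_b$ be the hyperbolic translation taking $b$ to $o$. Its conformal factor on $S^n$ is
$$P_b(p)=\bigl(\cosh|\alpha|-\sinh|\alpha|\,\langle\alpha/|\alpha|,p\rangle\bigr)^{-1}.$$
We have $|\gamma_bp-\gamma_bq|^2=P_b(p)P_b(q)|p-q|^2$ and $|\nabla_b\log P_b|=1$. Also
$$\begin{aligned}\log P_b(p)&=\langle\alpha,p\rangle+\tfrac12\bigl(\langle\alpha,p\rangle^2-|\alpha|^2\bigr)+O(|\alpha|^3),\\ \gamma_b(p)&=P_b(p)\bigl(p-\alpha+\tfrac12\langle\alpha,p\rangle\alpha+O(|\alpha|^3)\bigr).\end{aligned}\tag{1}$$

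Given $T\subset T_o\mathbb H$, write $p\in S^n$ as $p=x+z$ with $z\in T$ and $x\in T^\perp\cong\mathbb R^2$. Put
$$s=|x|=\sin r,\qquad c=|z|=\cos r,\qquad\hat x=x/s,\qquad\hat z=z/c,$$
and let $\theta$ be the argument of $x$. A prime denotes $\partial_r$. We write $D_z$ for the derivative along the $(n-2)$-spheres $x=\text{const}$. We write $D_H=(\partial_r,D_z)$ for the derivative along the hemispheres $\theta=\text{const}$.

Let $E$ denote the mean over $S^n$. The density in $r$ is proportional to $sc^{n-2}$, so integration by parts gives
$$E[s^{j+1}c\,\varphi']=E\bigl[((N+j)s^2-j-2)s^j\varphi\bigr],\qquad j=0,2.\tag{2}$$
In particular $Es^2=2/N$ and $Es^4\le8/n^2$. Applying (2) to $|\varphi|^2$ gives
$$N\,E\,s^2|\varphi|^2\le3E|\varphi|^2+E\,s^2c^2|\varphi'|^2.\tag{3}$$

Let $\mathcal F$ be the set of nonzero continuous functions in $W^{1,4}(S^n)$ that vanish on $F$. For $\varphi\in\mathcal F$ put
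$$Q_\varphi(b)=\frac{E[\varphi^2P_b^n]}{E[|\nabla\varphi|^4P_b^{n-4}]^{1/2}}.$$
This is the quotient $\|\tilde\varphi\|_2^2/\|\nabla\tilde\varphi\|_4^2$ for $\tilde\varphi=\varphi\circ\gamma_b^{-1}$. It is smooth in $b$, and $|\nabla\log Q_\varphi|\le2n$.

**Lemma 5.** *Wherever $nQ_\varphi\ge100$, we have $\Delta_T(Q_\varphi^N)\ge\frac{nN}{4}Q_\varphi^N$ for all $T$.*

*Proof.* By Möbius invariance we may work at $o$. Write $Q=Q_\varphi=I/S$ as in the definition. By (1), $\Delta_TP_b^q=q((q+1)c^2-n+1)$ at $o$. With (2) and Hölder's inequality this gives
$$\Delta_TI=-2nE[sc\,\varphi\varphi']\ge-4\sqrt{nIS},\qquad\Delta_TS\le-(n-4)S.$$
Also $|\nabla S|\le nS/2$. Put $t=|\nabla_TQ|/Q$. If $nQ\ge100$, then
$$\Delta_TQ\ge(n-4)Q-4\sqrt{nQ}-ntQ\ge(n/2-nt)Q.$$
Hence $\Delta_T(Q^N)\ge NQ^N(n/2-nt+nt^2)\ge nNQ^N/4$. ∎

**Lemma 6.** *The functions $Q_\varphi$, $\varphi\in\mathcal F$, are uniformly bounded on $W$.* (The bound may depend on $n$ and $f$.)

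*Proof.* Suppose $Q_{\varphi_j}(b_j)\to\infty$ with $b_j\in W$. Pass to $f_j=\gamma_{b_j}\circ f$ and $F_j=\gamma_{b_j}F$. The hull of $F_j$ is within distance 2 of $o$, so $\operatorname{diam}F_j$ is bounded below. After composing with Möbius maps from a compact set, we may assume that $0,\infty\in F_j$ in stereographic coordinates. This changes the quotients at $o$ by bounded factors.

Since $0$ and $\infty$ each have one preimage, we can normalize the source so that Lemma 3 applies. Let $f_\infty$ be a limit. Choose a smooth loop in $\mathbb R^n\setminus f_\infty(B_{f_\infty})$ that has a nonclosed lift, and span it by a smooth map $\beta:\overline{\mathbb D}\to\mathbb R^n$.

By stability of the degree, for large $j$ the map $f_j$ has $k$ distinct local inverse branches in a fixed neighborhood of the loop, and these converge to the branches of $f_\infty$. So there is $\varepsilon>0$ such that, for large $j$ and $|y|<\varepsilon$, the boundary of $\beta+y$ has a nonclosed $f_j$-lift. Each such disc $\beta+y$ must meet $F_j$.

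If $\varphi$ vanishes on $F_j$, Morrey's inequality on the two-dimensional disc now gives
$$|\varphi(\beta(0)+y)|^4\le C\int_{\mathbb D}|\nabla\varphi|^4\circ(\beta+y)\qquad\text{for a.e. }|y|<\varepsilon.$$
Integrate in $y$ and use the Poincaré inequality on $S^n$. This yields $\|\varphi\|_2\le C\|\nabla\varphi\|_4$ with $C$ independent of $j$, a contradiction. ∎

Call a point $b\in\mathbb H$ **good** if $Q_\varphi(b)\le200/n$ for all $\varphi\in\mathcal F$.

## 5. The main function, and the proof of Theorem 1

Let $g_1(p),\dots,g_k(p)\in S^n\subset\mathbb R^N$ be the preimages of $p$, counted with multiplicity. Off $F$ they are locally quasiconformal functions of $p$. A bar denotes the average over $i=1,\dots,k$. We usually drop the index $i$, and from now on $E$ includes the average over $i$. Put
$$m=\bar g,\qquad u_i=g_i-m,\qquad w^2=\overline{|u|^2}=1-|m|^2,\qquad\lambda_i=(kJ_{g_i})^{1/n}.$$
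Then
$$\|Dg\|\le(K/k)^{1/n}\lambda\le\lambda,\qquad E\lambda^n=1,\qquad u=0\text{ on }F.\tag{4}$$

For smooth $\varphi$, the push-forward $\sum_i\varphi(g_i)$ is continuous and lies in $W^{1,n}(S^n)$ [HKM, Chapter 14]. The same then holds for every Lipschitz function of $(p,g_1,\dots,g_k)$ that is symmetric in the $g_i$. Indeed, such a function is a uniform limit of symmetric polynomials with uniformly bounded gradients, and these are polynomials in $p$ and in power sums. This justifies the integrations by parts below. Since $F$ has measure zero, derivatives may be computed branch by branch.

For $a,b\in\mathbb H$, the values of $Ew^2$ and $E\lambda^2$ for the map $\gamma_b\circ f\circ\gamma_a^{-1}$ are
$$\begin{aligned}V(a,b)&=E\Bigl[\frac1{2k^2}\sum_{i,j}|g_i-g_j|^2P_a(g_i)P_a(g_j)\,P_b^n\Bigr],\\ \mathcal E(a,b)&=E\bigl[\lambda^2P_a(g)^2P_b^{n-2}\bigr].\end{aligned}\tag{5}$$
Both lie in $[0,1]$. By [DE] there is a unique point $a(b)$, the conformal barycenter, such that
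$$E[\gamma_{a(b)}(g)\,P_b^n]=0.\tag{6}$$
It is the nondegenerate minimum of $a\mapsto-E[P_b^n\log P_a(g)]$, so it depends smoothly on $b$. We regard $V$ and $\mathcal E$ as functions of $b$ by setting $a=a(b)$, and we define
$$\mathcal M=\tfrac{73}{72}V-\mathcal E.$$

**Proposition 7.** *There is an absolute constant $n_0$ with the following property. If $n\ge n_0$, there are $\kappa_1,\kappa_2>0$, depending only on $n,K,k$, such that $\Delta_T\mathcal M\ge\kappa_1$ and $|\nabla\mathcal M|\le\kappa_2$ at every good point, for every $T$.*

*Proof of Theorem 1.* Consider the family consisting of $\mathcal M$ and the functions
$$\Phi_\varphi=(nQ_\varphi/100)^N-3,\qquad\varphi\in\mathcal F.$$
We have $-1\le\mathcal M\le2$. By Lemma 6 and the bound on $\nabla\log Q_\varphi$, the $\Phi_\varphi$ and their gradients are uniformly bounded on $W$. So the supremum $\Phi$ of the family is bounded and continuous there.

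If $\Phi_\varphi(b)\ge\Phi(b)-1$, then $\Phi_\varphi(b)\ge-2$. So $nQ_\varphi(b)\ge100$, and Lemma 5 gives $\Delta_T\Phi_\varphi(b)\ge1$.

If $\mathcal M(b)\ge\Phi(b)-1$, then $(nQ_\varphi(b)/100)^N\le6$ for every $\varphi$. So $b$ is good, and Proposition 7 applies.

Lemma 4 now shows that $S^n\setminus F$ is simply connected. This contradicts Section 2. ∎

It remains to prove Proposition 7.

## 6. A matrix inequality

**Lemma 8.** *Let $k\ge2$, and let $\Lambda_1,\dots,\Lambda_k$ be $N\times N$ matrices with $\|\Lambda_i\|\le\lambda_i$ and $\det\Lambda_i=\lambda_i^N/k>0$. Put $U_i=\Lambda_i-\bar\Lambda$. For every unit vector $\xi$,*
$$|\bar\Lambda|^2+\overline{|U\xi|^2}\le n\,\overline{\lambda^2}+\tfrac32\,\overline{(\lambda^2-|\Lambda\xi|^2)}+\tfrac12|\bar\Lambda\xi|^2+\overline{(\lambda-1)^2}.$$

*Proof.* The squared singular values $t_j$ of $\Lambda_i/\lambda_i$ lie in $[k^{-2},1]$ and have product $k^{-2}$. Since $\sum(1-t_j)\ge1-\prod t_j$, we get $|\Lambda_i|^2\le(n+k^{-2})\lambda_i^2$.

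Let $\nu_i=\Lambda_i^{-\mathsf T}\xi/|\Lambda_i^{-\mathsf T}\xi|$, the oriented unit normal of $\Lambda_i(\xi^\perp)$. If $\nu_i\ne\nu_j$, let $\Pi$ be the orthogonal projection onto $(\nu_i-\nu_j)^\perp$. The restrictions of $\Pi\Lambda_i$ and $\Pi\Lambda_j$ to $\xi^\perp$ have determinants of opposite signs. Their least singular values are at least $\lambda_i|\nu_i-\nu_j|/(2k)$ and $\lambda_j|\nu_i-\nu_j|/(2k)$. The segment joining them contains a singular map, so
$$\bigl|(\Lambda_i-\Lambda_j)|_{\xi^\perp}\bigr|^2\ge\frac{(\lambda_i+\lambda_j)^2}{4k^2}|\nu_i-\nu_j|^2\ge\frac{\lambda_i\lambda_j}{k^2}|\nu_i-\nu_j|^2.$$
Averaging over $i,j$ gives $\overline{|U|_{\xi^\perp}|^2}\ge k^{-2}\bigl((\bar\lambda)^2-|\overline{\lambda\nu}|^2\bigr)$. Therefore
$$|\bar\Lambda|^2+\overline{|U\xi|^2}=\overline{|\Lambda|^2}-\overline{|U|_{\xi^\perp}|^2}\le n\,\overline{\lambda^2}+\overline{(\lambda-1)^2}+k^{-2}|\overline{\lambda\nu}|^2.$$

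Put $d_i=\lambda_i^2-|\Lambda_i\xi|^2$. For $t\in[k^{-2},1]$ we have $1/t\le1+k^2(1-t)$. Hence $\lambda^2|\Lambda^{-\mathsf T}\xi|^2\le1+k^2d/\lambda^2$, and so
$$\langle\Lambda\xi,\lambda\nu\rangle=\lambda/|\Lambda^{-\mathsf T}\xi|\ge\lambda^2-k^2d/2.$$
This means that $|\Lambda\xi-\lambda\nu|^2\le(k^2-1)d$. Consequently
$$k^{-2}|\overline{\lambda\nu}|^2\le\Bigl(k^{-1}|\bar\Lambda\xi|+\sqrt{(1-k^{-2})\bar d}\Bigr)^2\le\tfrac12|\bar\Lambda\xi|^2+\tfrac32\bar d.$$
The last step is Cauchy–Schwarz, with $2k^{-2}+\frac23(1-k^{-2})\le1$. ∎

## 7. Proof of Proposition 7

In this section $n$ is large, and **all constants $C$ and all constants in $O(\cdot)$ are absolute**. In particular they do not depend on $n$ or $k$.

By Möbius invariance we may assume that the good point is $o$ and that $a(o)=o$. Thus $Eg=0$. Fix $T$ and use the coordinates of Section 4. Define
$$A=N\,E[g\otimes z]:T\to\mathbb R^N,\qquad v=m-Az,\qquad h=su'-cu.$$
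Then $g=Az+v+u$, $Ev=0$ and $E[v\otimes z]=0$. Define also
$$\ell=\lambda^2-1,\qquad\psi=\tfrac2n(\lambda^n-1)-\ell,\qquad\rho=\lambda^2-|g'|^2,\qquad\sigma=(n-1)\lambda^2-|D_Hg|^2.$$
We have $\psi\ge0$ by convexity. By (4), $E\psi=-E\ell$ and $0\le\rho\le\sigma$. Finally put
$$X=E(w^2-s^2),\qquad Z_0=E\bigl[\psi+|h|^2+|v|^2+s^2(\sigma+|D_zu|^2+|D_Hv|^2)\bigr],\qquad Z=Z_0+|X|.$$
The quantity $Z$ vanishes for the spherical winding map with axis $T\cap S^n$. We will prove that
$$\tfrac1N\Delta_T\mathcal M\ge\bigl(\tfrac1{72}-Cn^{-1/4}\bigr)Z.\tag{7}$$
By (3), $Es^2|v|^2\le CZ/n$. We use this without further comment.

### Step 1. A priori bounds

We have $|\nabla w|^2\le\overline{\lambda^2}$ and $E\lambda^4\le1$. Since $o$ is good, $Ew^2\le200/n$.

The first two nonzero eigenvalues of $S^n$ are $n$ and $2n+2$. Let $m_*$ be the part of $m$ in spherical harmonics of degree at least two. Then
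$$nE|m|^2+(n+2)E|m_*|^2\le E|Dm|^2\le nE\lambda^2,$$
so $E\psi+E|m_*|^2\le Ew^2$. The Poincaré inequality also gives $E\langle m,\xi\rangle^2\le1/n$ for unit vectors $\xi$. Note that $v-m_*$ is linear in the two variables $x$. With $G=E[g\otimes g]$, it follows that
$$E\psi+Ew^2+E|v|^2+\|G\|\le C/n,\qquad\|A\|^2\le N/n.\tag{8}$$
In particular, for every scalar or vector valued $\varphi$,
$$|E[g\otimes\varphi]|^2\le(C/n)\,E|\varphi|^2.\tag{9}$$

Let $B=A^{\mathsf T}A-I$ on $T$. Since $E|g|^2=1$,
$$\operatorname{tr}B=-N(X+E|v|^2).\tag{10}$$
The eigenvalues of $B$ lie in $[-1,1/n]$, and $\operatorname{tr}B\ge-C$. Hence $|B|\le C$.

As a function of $\ell$, $\psi$ vanishes to second order at 0 and has second derivative $(n/2-1)(1+\ell)^{n/2-2}$. Therefore
$$n\ell^2\le C\psi\ \text{ if }|\ell|\le1/n,\qquad|\ell|+\ell^2\le C\psi\ \text{ if }|\ell|\ge1/n.\tag{11}$$
So $E\ell^2\le C\min(Z,1/n)$.

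The set $\{Ns^2\ge1\}$ has measure $(1-1/N)^{(n-1)/2}\ge e^{-1/2}$. Hence the set
$$\Omega_0=\{(p,i):Ns^2\ge1,\ \tfrac12\le\lambda_i\le2\}$$
has measure at least $\frac12$. By (4), $\sigma\ge(n-1)(1-(K/k)^{2/n})\lambda^2$. Thus
$$Z\ge Es^2\sigma\ge\frac{n-1}{8N}\bigl(1-(K/k)^{2/n}\bigr)>0.\tag{12}$$

### Step 2. Integral identities

We have $2\overline{\langle h,u\rangle}=s(w^2)'-2cw^2$, and hence $\overline{s^2|u'|^2}=\overline{|h|^2}+sc(w^2)'-c^2w^2$. For $j=2,4$, formula (2) gives
$$Es^j|u'|^2=Es^{j-2}|h|^2+E\bigl[((n+j)s^j-(j+1)s^{j-2})w^2\bigr].$$
Also $-\operatorname{div}(s^j\nabla z)=(n+j)s^jz$, and $z$ does not depend on $\theta$. So the expression $Es^j(|D_Hm|^2-(n+j)|m|^2)$ is unchanged when $m$ is replaced by $v$. Adding these facts and using $|m|^2+w^2=1$, we get for $j=2,4$
$$\begin{aligned}&(n-1)Es^j\ell+(j+1)Es^{j-2}(w^2-s^2)\\&\qquad=E\bigl[s^j(\sigma+|D_zu|^2+|D_Hv|^2-(n+j)|v|^2)+s^{j-2}|h|^2\bigr].\end{aligned}\tag{13}$$

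Next, pointwise,
$$|cg'+sg|^2=1+c^2(\ell-\rho),\qquad s(cg'+sg)=s(cv'+sv)+(u+ch).\tag{14}$$
Square the second identity and average. We have $\overline{u+ch}=0$, and (2) gives $2E\,c\langle h,u\rangle=E[((n+3)s^2-4)w^2]$. Therefore
$$E[(4-(n+3)s^2)w^2]=X+E\bigl[c^2|h|^2+s^2|cv'+sv|^2+s^2c^2\rho\bigr]-Es^2c^2\ell.\tag{15}$$

Put $Y=Es^2(w^2-s^2)$. By (2), the left side of (15) equals $4X-(n+3)Y$. Identity (13) with $j=2$ gives $Es^2\ell=O(Z/n)$. Then (13) with $j=4$ and (15) give
$$(n-1)Es^4\ell+5Y=O(Z),\qquad Es^4\ell+(n+3)Y=O(Z).$$
Hence
$$|Es^2\ell|+|Es^4\ell|+|Y|\le CZ/n.\tag{16}$$

On each sphere $x=\text{const}$, the function $Az$ has eigenvalue $(n-2)/c^2$. Since $E\langle Az,v\rangle=0$, this gives
$$(n-2)E|Az|^2=Ec^2|D_z(Az)|^2\le Ec^2|D_zm|^2\le(n-2)Ec^2\lambda^2.$$
Now $E|Az|^2=Ec^2-X-E|v|^2$, and $Ec^2\lambda^2\le Ec^2+CZ/n$ by (16). So $X\ge-E|v|^2-CZ/n$, and
$$|X|\le X+2Z_0+CZ/n.\tag{17}$$

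### Step 3. The extended differential

Extend $Dg_i(p)$ by zero on $\mathbb Rp$, and put $\Lambda_i=Dg_i+\lambda_i\,g_i\otimes p$. These matrices satisfy the hypotheses of Lemma 8. Let $U=\Lambda-\bar\Lambda$ and $\zeta=(\lambda-1)g$, so that $|\zeta|\le|\ell|$. Since $\hat x=c\,\partial_r+sp$ and $\hat z=-s\,\partial_r+cp$, we have
$$\begin{gathered}\bar\Lambda\hat x=cv'+sv+s\bar\zeta,\qquad sU\hat x=u+ch+s^2(\zeta-\bar\zeta),\\ \Lambda\hat z=A\hat z+cv-sv'-h+c\zeta,\qquad|\Lambda\hat x|^2=\lambda^2-c^2\rho.\end{gathered}\tag{18}$$
On $T\cap\hat z^\perp$ we have $\Lambda-A=D_z(v+u)$. So $\Theta=\bigl|\Lambda|_T-A\bigr|$ satisfies $Es^2\Theta^2\le CZ$.

The matrix $\lambda^2I-\Lambda^{\mathsf T}\Lambda$ lies between $0$ and $\lambda^2I$. Its trace on $T\oplus\mathbb R\hat x$ is $\sigma$. If $\Pi_T$ denotes the projection onto $T$, it follows that
$$|A^{\mathsf T}\Lambda-\lambda^2\Pi_T|\le\lambda(\sqrt\sigma+\Theta).$$
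Where $\lambda\le2$, this gives
$$|B|^2\le C(n\ell^2+\sigma+\Theta^2),\qquad|A^{\mathsf T}\Lambda\hat x|^2\le C(\ell^2+\sigma+\Theta^2).$$
The second inequality holds trivially where $\lambda>2$.

Averaging the first inequality over $\Omega_0$ gives $|B|^2\le CnZ$. The second gives $Es^2|A^{\mathsf T}U\hat x|^2\le CZ$, and so $E|A^{\mathsf T}u|^2\le CZ$ by (18). Together with Step 1, this shows that $e_0:=A^{\mathsf T}g-z=Bz+A^{\mathsf T}(v+u)$ satisfies
$$E|e_0|^2\le C\min(Z,1/n).\tag{19}$$

### Step 4. Derivatives of the barycenter

For $\xi$ in an orthonormal basis of $T$, write
$$a(\exp_ot\xi)=\exp_o\bigl(tL\xi+\tfrac12t^2\tau_\xi+\cdots\bigr).$$
Here $L:T\to\mathbb R^N$ is linear. Put $\tau=\sum_\xi\tau_\xi$, $e=L^{\mathsf T}g-z$ and $\delta=|L|^2-(n-1)$. By (1), at $b=o$,
$$\begin{aligned}\nabla_T\log P_b&=z,&\Delta_T\log P_b&=c^2-(n-1),\\ \nabla_T\log P_{a(b)}(g)&=z+e,&\Delta_T\log P_{a(b)}(g)&=|z+e|^2-(n-1)-\delta+\langle\tau,g\rangle.\end{aligned}\tag{20}$$
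Differentiating (6) once and twice, and using $Eg=0$, we obtain
$$L=A+E[g\otimes e],\qquad(I-G)\tau=E\bigl[g\,\bigl(-N(N+1)s^2+2(N+1)\langle z,e\rangle+2|e|^2\bigr)\bigr].\tag{21}$$

The first equation is equivalent to $(I-G)L=\frac nNA$. So $\|L\|\le C$ and $|e|\le C$. Since $T$ is arbitrary, (5) gives $|\nabla\mathcal M|\le Cn$. This is the required gradient bound.

By (9) and (21), $|L-A|^2\le(C/n)E|e|^2$. Since $e=e_0+(L-A)^{\mathsf T}g$, estimate (19) yields
$$E|e|^2\le C\min(Z,1/n),\qquad|L-A|^2\le CZ/n.\tag{22}$$
Also $|Es^2g|=|Es^2v|\le C\sqrt Z/n$. Hence, by (21),
$$|\tau|\le Cn\sqrt Z.\tag{23}$$

Let $y=E\langle z,e\rangle$. The definition of $A$ gives $\langle L,A\rangle=n-1+Ny$. Pairing the first equation of (21) with $L$ and with $A$ gives
$$\delta=(N+1)y+E|e|^2,\qquad ny=\operatorname{tr}B+E\langle e_0,e\rangle.$$
By (10),
$$y=-X-E|v|^2+O(Z/n),\qquad\delta/N=y+O(Z/n).\tag{24}$$

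Finally, $2\langle z,\bar e\rangle=(|Lz|^2-c^2)-(w^2-s^2)-|m-Lz|^2$. Moreover $Es^2(|Lz|^2-c^2)=\delta\,E[s^2c^2]/(n-1)$. By (16), (22) and (24),
$$Es^2\langle z,e\rangle=O(Z/n).\tag{25}$$

### Step 5. Fourth moments

Put $\omega=|u|^2+w^2-2s^2$. We claim that
$$E\omega^2\le CZ/n,\qquad E\,|\ell||e|\le Cn^{-1/4}Z.\tag{26}$$

Let $\eta=|u|-s$. By (14), $|\eta|\le|h|+s(|\ell|+\sqrt\rho+|v'|+|v|)$. By the definition of $h$, $|s\eta'|\le|h|+|\eta|$. So $E\eta^2\le CZ$, and (3) gives $Es^2\eta^2\le CZ/n$.

The Poincaré inequality applied to $\varphi^2$ reads
$$E\varphi^4\le(E\varphi^2)^2+\tfrac4nE\,\varphi^2|\nabla\varphi|^2.\tag{27}$$
Take $\varphi=|\bar e|$. Then $\varphi^2|\nabla\varphi|^2\le C(\varphi^2+\overline{\ell^2})$, so (22) gives $E|\bar e|^4\le CZ/n$.

Since $o$ is good, (27) also gives $E\varphi^4\le Cn^{-2}E|\nabla\varphi|^4$ for $\varphi\in\mathcal F$. Let $\Xi$ be either $|L^{\mathsf T}u|$ or $\eta_+=\max(\eta,0)$. In both cases $\Xi$ vanishes on $F$, and
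$$0\le\Xi\le C,\qquad|\nabla\Xi|\le C(1+\lambda+\bar\lambda),\qquad E\,\Xi^2\le CZ.$$
Taking $\varphi=(\overline{\Xi^6})^{1/4}$ gives
$$E\,\Xi^6\le Cn^{-2}E\,\Xi^2|\nabla\Xi|^4\le Cn^{-2}E(\Xi^2+\ell^2)\le CZ/n^2.$$
By Cauchy–Schwarz, $E\,\Xi^4\le CZ/n$.

Now $e=\bar e+L^{\mathsf T}u$, and $\eta^4\le\eta_+^4+s^2\eta^2$ because $\eta\ge-s$. So $E|e|^4+E\eta^4\le CZ/n$. The first claim in (26) follows, since $|u|^2-s^2=\eta(\eta+2s)$. The second follows from (11) and the inequalities
$$|\ell||e|\le n^{-1/2}(n\ell^2+|e|^2),\qquad|\ell||e|\le n^{-1/4}|\ell|^{4/3}+n^{3/4}|e|^4,$$
used for $|\ell|\le1/n$ and $|\ell|>1/n$ respectively.

### Step 6. The second variations

Differentiate (5) using (20). This gives
$$\Delta_T\mathcal E=E\,\lambda^2\bigl[n(2-Ns^2)+4N\langle z,e\rangle+6|e|^2-2\delta+2\langle\tau,g\rangle\bigr].$$
In $\Delta_TV$, the term $|g_i-g_j|^2$ is multiplied by
$$(n+2)(4-(n+3)s^2)+2(n+3)\langle z,e_i+e_j\rangle+|e_i+e_j|^2+|e_i|^2+|e_j|^2-2\delta+\langle\tau,g_i+g_j\rangle.$$
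Drop the three squares, and note that $k^{-1}\sum_j|g_i-g_j|^2=\omega_i+2s^2$. We get
$$\Delta_TV\ge(n+2)E[(4-(n+3)s^2)w^2]-2\delta Ew^2+E\bigl[(\omega+2s^2)\bigl(2(n+3)\langle z,e\rangle+\langle\tau,g\rangle\bigr)\bigr].$$

By (9), both $E\lambda^2g=E\ell g$ and $E(\omega+2s^2)g$ are $O(\sqrt{Z/n})$. By (23), the terms containing $\tau$ are therefore $O(\sqrt n\,Z)$. Using (8), (16), (22), (24) and (26), we obtain
$$-\tfrac1N\Delta_T\mathcal E=(n-1)Es^2\ell+2E\psi+2X+2E|v|^2+O(n^{-1/4}Z).$$
By (13) with $j=2$, this becomes
$$-\tfrac1N\Delta_T\mathcal E\ge-X+E\bigl[2\psi+|h|^2+s^2(\sigma+|D_zu|^2+|D_Hv|^2)-(Ns^2-2)|v|^2\bigr]-Cn^{-1/4}Z.\tag{28}$$

In the bound for $\Delta_TV$, all terms after the first are $O(\sqrt n\,Z)$, by (8) and (22)–(26). So (15) and (16) give
$$\tfrac1N\Delta_TV\ge X+Es^2c^2(\rho+|v'|^2)-Cn^{-1/2}Z.\tag{29}$$

### Step 7. The angular derivative

The sum of (28) and (29) still contains the indefinite term $-(Ns^2-2)|v|^2$. We control it with Lemma 8. Write $v=v_0+v_1$, where $v_0$ is the average of $v$ over $\theta$.

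The squared norm of $\Lambda$ on $T\oplus\mathbb R\hat x$ is $n\lambda^2-\sigma$. In the remaining unit direction, $\bar\Lambda$ equals $s^{-1}\partial_\theta v$. Hence
$$|\bar\Lambda|^2+\overline{|U\hat x|^2}=s^{-2}|\partial_\theta v|^2+\overline{n\lambda^2-\sigma-|D_zu|^2-|U\hat z|^2}.$$
Lemma 8 with $\xi=\hat x$ therefore gives
$$s^{-2}|\partial_\theta v|^2\le\overline{\sigma+|D_zu|^2+\tfrac32c^2\rho+|U\hat z|^2+\ell^2}+\tfrac12|\bar\Lambda\hat x|^2.$$

Multiply by $s^2$ and integrate over $\{s^2\le n^{-1/2}\}$. On the left, apply Wirtinger's inequality in $\theta$. On the right, use (18), which gives $U\hat z=-h+c(\zeta-\bar\zeta)$. The integral of $|v_1|^2$ over the complementary set is at most $n^{1/2}Es^2|v|^2\le Cn^{-1/2}Z$. We conclude that
$$E|v_1|^2\le E\bigl[s^2(\sigma+|D_zu|^2)+\tfrac32s^2c^2\rho+\tfrac12s^2c^2|v'|^2\bigr]+Cn^{-1/2}Z.\tag{30}$$

Add (28) and (29), and use two thirds of (30). The result is
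$$\tfrac1N\Delta_T(V-\mathcal E)\ge E\bigl[2\psi+|h|^2+\tfrac13s^2(\sigma+|D_zu|^2)\bigr]+q(v)+\tfrac23E|v_1|^2-Cn^{-1/4}Z,\tag{31}$$
where
$$q(v)=E\bigl[s^2|D_Hv|^2+\tfrac23s^2c^2|v'|^2-(Ns^2-2)|v|^2\bigr]=q(v_0)+q(v_1).$$

For $v_1$, formula (2) gives
$$E(Ns^2-2)|v_1|^2=2E\,sc\langle v_1,v_1'\rangle\le\tfrac58E|v_1|^2+\tfrac85Es^2c^2|v_1'|^2.$$
Hence
$$q(v_1)+\tfrac23E|v_1|^2\ge\tfrac1{15}Es^2|D_Hv_1|^2+\tfrac1{24}E|v_1|^2.\tag{32}$$

For $v_0$, note that $s^3c^{n-2}$ is the radial density of the sphere $S^{n+2}\subset\mathbb R^4\times T$. That sphere has first eigenvalue $n+2\ge N$. Regard $v_0$ as a function on it. Since $Ev_0=0$, formula (2) gives $NEs^2v_0=E\,sc\,v_0'$. So the Poincaré inequality on $S^{n+2}$ yields
$$NEs^2|v_0|^2\le Es^2|D_Hv_0|^2+\tfrac12|NEs^2v_0|^2\le Es^2|D_Hv_0|^2+\tfrac12Es^2c^2|v_0'|^2.$$
Add two thirds of this inequality to one third of (3). We get
$$q(v_0)\ge\tfrac13Es^2|D_Hv_0|^2+E|v_0|^2.\tag{33}$$

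### Step 8. Conclusion

By (31)–(33),
$$\tfrac1N\Delta_T(V-\mathcal E)\ge\tfrac1{24}Z_0-Cn^{-1/4}Z.$$
By (29) and (17),
$$\tfrac1N\Delta_TV\ge|X|-2Z_0-Cn^{-1/2}Z.$$
Adding $\frac1{72}$ of the second inequality to the first proves (7).

The constant in (7) is absolute. So there is an absolute $n_0$ such that, by (12), for all $n\ge n_0$,
$$\Delta_T\mathcal M\ge\frac{NZ}{100}\ge\frac{n-1}{800}\bigl(1-(K/k)^{2/n}\bigr)>0.$$
The gradient bound was proved in Step 4. This proves Proposition 7 and completes the proof of Theorem 1. ∎
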